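\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Corollary}[Th]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jt}{\langle t\rangle}

\begin{document}

\title[Biharmonic wave maps in the critical dimension]{Biharmonic wave maps: Large data regularity and soliton resolution in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study equivariant biharmonic wave maps of arbitrary energy in the energy-critical dimension four. For every compact target, a solution is global and scatters unless it bubbles off a nonconstant biharmonic map. In particular, all radial solutions are global and scatter. For corotational maps into $S^4$ we prove soliton resolution, for all times and any number of bubbles. Unlike wave maps, these solutions have infinite speed of propagation. We replace the arguments on light cones by unique continuation for a Schr\"odinger system.
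\end{abstract}

\maketitle

\section{Introduction}

Let $N\subset\R^L$ be a smooth compact submanifold without boundary. A biharmonic wave map is a map $u:[0,T)\times\R^n\to N$ satisfying
\begin{equation}\label{eq}
\partial_t^2u+\Delta^2u\perp T_uN .
\end{equation}
This is the equation of motion of a stiff elastic body constrained to $N$. It conserves the energy
\[
E(u)=\tfrac12\|\vec u\|_{L^2}^2,\qquad \vec u:=(\partial_tu,\Delta u),
\]
and it is invariant under $u\mapsto u(\lambda^2t,\lambda x)$. This scaling preserves the energy exactly when $n=4$, which is the dimension considered here.

For wave maps the critical dimension is two, and large solutions are well understood. Radial wave maps are globally regular by work of Christodoulou and Tahvildar-Zadeh \cite{CTZ} and, for all compact targets, of Struwe \cite{StruweRad}. Struwe \cite{StruweEq} also showed that equivariant singularities arise from the bubbling of harmonic maps, and Sterbenz and Tataru \cite{ST} proved the threshold theorem without symmetry. The resolution of equivariant solutions into harmonic maps and radiation is due to C\^ote \cite{Cote} and Jia and Kenig \cite{JK} along a sequence of times, and to Duyckaerts, Kenig, Martel and Merle \cite{DKMM} and Jendrej and Lawrie \cite{JL} for all times. These proofs rely on light cones. For dispersive equations with infinite speed of propagation, large data resolution theorems mostly use special structure, such as self-duality \cite{KKO} or integrability \cite{GGM}.

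Much less is known about \eqref{eq}. Herr, Lamm, Schmid and Schnaubelt \cite{HLSS} proved local wellposedness in high regularity together with a blow-up criterion. Global weak solutions into spheres were constructed in \cite{HLS}. Schmid obtained global regularity for $n\le2$ in \cite{Schmid1}, extending \cite{FO}. In \cite{Schmid2} he treated small data in the critical Besov space for $n\ge3$ and a class of analytic targets. We are not aware of any earlier global regularity, scattering or resolution theorem for large data in dimension four.

We prove such theorems under a symmetry assumption. Let $G$ be a closed group with $SU(2)\subset G\subset O(4)$ which acts orthogonally on $\R^L$ and preserves $N$. A map is \emph{equivariant} if $u(gx)=g\cdot u(x)$ for all $g\in G$. The trivial action gives the \emph{radial} maps into an arbitrary target. The standard action of $O(4)$ on the unit sphere $S^4\subset\R^4\times\R$ gives the \emph{corotational} maps
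\begin{equation}\label{corot}
u=\Big(\frac{x}{|x|}\sin\phi(t,|x|),\ \cos\phi(t,|x|)\Big).
\end{equation}
A \emph{bubble} is a smooth nonconstant equivariant map $Q:\R^4\to N$ with $\Delta^2Q\perp T_QN$ and $\nabla^2Q\in L^2$. We put $Q_\lambda=Q(\cdot/\lambda)$ and $\vec Q_\lambda=(0,\Delta Q_\lambda)$. A \emph{free wave} is an $\R^L$-valued solution of $\partial_t^2w+\Delta^2w=0$ with finite energy. Equivalently, $\partial_tw+i\Delta w=e^{it\Delta}f$ for some $f\in L^2$.

\begin{Th}\label{main}
Let $u_0:\R^4\to N$ and $u_1\in T_{u_0}N$ be equivariant, with $\nabla u_0,u_1\in H^k(\R^4)$ for all $k$. Let $u$ be the solution of \eqref{eq} with these data and maximal existence time $T_m$. Set $\sigma(t)=\sqrt{T_m-t}$ if $T_m<\infty$, and $\sigma(t)=\sqrt t$ if $T_m=\infty$. Then there is a free wave $w$ such that
\begin{equation}\label{exterior}
\lim_{t\to T_m}\|\vec u(t)-\vec w(t)\|_{L^2(|x|>\delta\sigma(t))}=0\qquad\text{for all }\delta>0 .
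\end{equation}
Moreover, we have the following.
\begin{itemize}
\item[(a)] Either $u$ scatters, meaning that $T_m=\infty$ and $\|\vec u(t)-\vec w(t)\|_{L^2}\to0$, or there are a bubble $Q$ with $E(Q)\le E(u)-E(w)$, times $t_n\to T_m$ and scales $\lambda_n=o(\sigma(t_n))$ such that
\[
u(t_n,\lambda_n\,\cdot)\to Q\qquad\text{in }H^2_{loc}(\R^4\setminus\{0\}).
\]
In particular, $u$ scatters if its energy is less than that of every bubble.
\item[(b)] If $u$ is radial, then $T_m=\infty$ and $u$ scatters.
\item[(c)] Suppose that $SU(2)$ has only finitely many fixed points in $N$. Then there is a set $\cG\subset[0,T_m)$ of density one at $T_m$ such that every sequence $t_n\to T_m$ in $\cG$ has a subsequence with
\[
\Big\|\vec u(t_n)-\vec w(t_n)-\sum_{j=1}^J\vec Q^{\,j}_{\lambda_{j,n}}\Big\|_{L^2}+\sum_{j=1}^J\frac{\lambda_{j,n}}{\lambda_{j+1,n}}\to0
\]
for some $J\ge0$, bubbles $Q^j$ and scales $\lambda_{j,n}>0$, where $\lambda_{J+1,n}=\sigma(t_n)$.
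\item[(d)] Suppose that $u$ is a corotational map into $S^4$. Then there are $J\ge0$, maps $Q^1,\dots,Q^J$ among the four inverse stereographic projections
\begin{equation}\label{stereo}
(1+|x|^2)^{-1}\big(\pm2x,\ \pm(1-|x|^2)\big),
\end{equation}
and scales $\lambda_j(t)>0$ such that, with $\lambda_{J+1}=\sigma$,
\[
\lim_{t\to T_m}\Big(\Big\|\vec u(t)-\vec w(t)-\sum_{j=1}^J\vec Q^{\,j}_{\lambda_j(t)}\Big\|_{L^2}+\sum_{j=1}^J\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\Big)=0 .
\]
\end{itemize}
\end{Th}

There is no restriction on the energy, and (a) and (b) hold for every compact target. Each map in \eqref{stereo} has energy $32\pi^2$, so corotational solutions of smaller energy scatter. This threshold is sharp. Indeed, truncations of \eqref{stereo} have nonzero degree and energy arbitrarily close to $32\pi^2$, whereas scattering forces $\|\nabla u(t)\|_{L^4}\to0$ and hence degree zero. Our proofs use the symmetry throughout, and we do not construct solutions with $T_m<\infty$.

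The main difficulty is \eqref{exterior}, which says that no energy remains at the self-similar scale $\sigma(t)$. The virial identity of \eqref{eq} is consistent with self-similar concentration, and we have no conserved quantity of higher order. We therefore argue as follows. In a parallel frame, the velocity and the tension field form a solution of a one-dimensional Schr\"odinger system with coefficients of size $r^{-2}$. A limit at the self-similar scale vanishes at time zero and emits no radiation. After a pseudoconformal transformation it thus vanishes at two times, and unique continuation shows that it is trivial.

For (d) we show that every entire limit of rescalings of $u$ is static. The bubbles \eqref{stereo} have a tail of size $\lambda/|x|$, and a solution which does not radiate cannot change the coefficient of this tail. This argument needs no modulation analysis of interacting bubbles.

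Several ideas are taken from earlier work. Radially parallel frames appear in \cite{CSU,StruweRad}, and logarithmic Gronwall arguments for \eqref{eq} in \cite{Schmid1}. The splitting into incoming and outgoing waves goes back to Enss \cite{Enss}; see \cite{KTV} for critical Schr\"odinger equations. Unique continuation from two times was proved by Zhang \cite{Zhang}, Kenig, Ponce and Vega \cite{KPV}, and Ionescu and Kenig \cite{IK}. We need a version with nonlocal terms, for which we give a direct proof. The second multiplier in Section~\ref{sec:proof} is modelled on \cite{JK}. The use of the tail of a nonradiating solution is inspired by Duyckaerts, Kenig and Merle \cite{DKM}.

The paper is organized as follows. Section~\ref{sec:prelim} derives the Schr\"odinger system, and Section~\ref{sec:apriori} contains a smoothing estimate and a continuation criterion. We extract the radiation in Section~\ref{sec:rad} and prove \eqref{exterior} in Section~\ref{sec:ss}. Theorem~\ref{main} is proved in Section~\ref{sec:proof}, up to the rigidity statement needed for (d), which follows in Section~\ref{sec:rigid}. The unique continuation lemma is in Appendix~\ref{sec:ucp}.

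\section{Notation and preliminaries}\label{sec:prelim}

Unless stated otherwise, constants depend only on $N$, the action of $G$ and $E(u)$. We write $r=|x|$, $\jt=1+|t|$ and $B_R=\{|x|<R\}$, and $E(u;\Omega)$ is the energy in $\Omega$. The function $\eta$ is a smooth radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. We use the following known results.
\begin{itemize}
\item By \cite[Theorem 1.1]{HLSS}, the data in Theorem~\ref{main} have a unique maximal solution. The maps $\nabla u$ and $u_t$ are continuous in time with values in every $H^k$. If $T_m<\infty$, then $\|\nabla u(t)\|_{L^\infty}+\|u_t(t)\|_{L^\infty}$ is unbounded. By uniqueness, $u$ is equivariant.
\item A weak solution $Q\in H^2_{loc}(\R^4,N)$ of $\Delta^2Q\perp T_QN$ is smooth, see \cite{Wang}.
\item Up to scaling, the corotational bubbles in $S^4$ are the maps \eqref{stereo}, see \cite{Cooper}.
\item If $i\psi_t+\Delta\psi=f'+f''$ on $I\times\R^4$ and $t_0\in I$, then by \cite{KY}
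\begin{equation}\label{kato}
\|r^{-1}\psi\|_{L^2L^2}\lesssim\|\psi(t_0)\|_{L^2}+\|rf'\|_{L^2L^2}+\|f''\|_{L^1L^2}.
\end{equation}
\item Riesz transforms are bounded on $L^2(\R^4,r^{-2}dx)$, see \cite{Stein}.
\end{itemize}

Let $P_z$ be the orthogonal projection onto $T_zN$. We denote by $A$ the second fundamental form, by $\mathrm{Rm}$ the curvature tensor, and by $D=P_u\partial$ the covariant derivative. Set
\[
\tau=D_j\partial_ju,\qquad \nu=A(u)(\partial_ju,\partial_ju),\qquad \zeta=u_t+i\tau,
\]
so that $\Delta u=\tau+\nu$. We also use the density
\[
\cD(u)=|u_t|^2+|\nabla^2u|^2+r^{-2}|\nabla u|^2 .
\]
The norms of the derivatives of $u$ are radial functions. Hardy's inequality and integration of $\partial_r(r^2|\nabla u|^2)$ give
\begin{equation}\label{basic}
\sup_{B_R}r^2|\nabla u|^2\lesssim\int_{B_R}\cD(u)\,dx\lesssim1\qquad\text{for all }R>0.
\end{equation}

Identify $\R^4$ with the quaternions and $SU(2)$ with the unit quaternions, acting from the left. Let $T_1,T_2,T_3$ be the skew matrices by which the imaginary units act on $\R^L$. An equivariant map is determined by its values on the positive real axis, which we call \emph{the ray}. Its angular derivatives are the vectors $T_au$. Together with \eqref{basic}, this yields
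\begin{equation}\label{ang}
|\nabla u|^2=|u_r|^2+r^{-2}\sum_a|T_au|^2,\qquad |\nabla^2u|\lesssim|\tau|+r^{-1}|\nabla u| .
\end{equation}
The difference $d=u(t)-u(t')$ satisfies $\|d\|_{L^2}\lesssim|t-t'|$. On $[1,2]$ we have $\|d\|_{C^1}\lesssim\|d\|_{L^2}^{1/4}\|d\|_{H^2}^{3/4}$. By scaling and \eqref{basic} it follows that
\begin{equation}\label{holder}
|d|+r|\nabla d|\lesssim\Big(\frac{|t-t'|}{r^2}\Big)^{1/4},\qquad
\|\nu(t)-\nu(t')\|_{L^2(r>R)}\lesssim\Big(\frac{|t-t'|}{R^2}\Big)^{1/4}.
\end{equation}

A \emph{factor of weight $j$} is a component of $\nabla^ju$ with $j\ge1$, or of $\nabla^{j-2}u_t$ with $j\ge2$. We write $\cR^l_k$ for any finite sum of products of at least $l$ factors with total weight $k$, whose coefficients are smooth functions of $u$.

\begin{Lemma}\label{cov}
For $k\ge0$ we have $(iD_t+D_jD_j)D^k\zeta=\cR^3_{k+4}$, where $D^k$ stands for $k$ spatial derivatives.
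\end{Lemma}

\begin{proof}
A normal field $\xi$ satisfies $P_u\partial_j\xi=-(\partial_jP_u)\xi$. Hence
\[
P_u\Delta\tau=D_jD_j\tau-(\partial_jP_u)A(\partial_ju,\tau),\qquad
P_u\Delta\nu=-2(\partial_jP_u)\partial_j\nu-(\Delta P_u)\nu .
\]
So \eqref{eq} reads $D_tu_t+D_jD_j\tau=\cR^3_4$. Commuting derivatives gives $D_t\tau=D_jD_ju_t+\cR^3_4$. This proves the case $k=0$. The other cases follow from $[D_\alpha,D_\beta]=\mathrm{Rm}(\partial_\alpha u,\partial_\beta u)$.
\end{proof}

Since $\nabla u\in L^2$, the function $u_r$ is integrable at infinity on the ray. The limit $p=u(t,\infty)$ is independent of $t$ by \eqref{holder}. Let $U(t,r):T_pN\to T_{u(t,r)}N$ be the parallel transport along the ray from infinity, and define
\[
\Psi=r^{3/2}U^{-1}\zeta,\qquad A_0=U^{-1}D_tU,\qquad V=-\sum_aU^{-1}(P_uT_a)^2U .
\]
The function $\Psi(t)$ is bounded in $L^2(0,\infty)$. Rescaling $u$ corresponds to the $L^2$-preserving rescaling of $\Psi$.

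\begin{Lemma}\label{gauge}
On the ray we have
\begin{equation}\label{schr}
i\Psi_t+\Psi_{rr}=F:=r^{-2}\big(\tfrac34+V\big)\Psi-iA_0\Psi+r^{3/2}U^{-1}\cR^3_4 .
\end{equation}
The matrix $V$ is bounded and symmetric, and the eigenvalues of $V(t,0)$ are of the form $k(k+2)$ with $k\in\mathbb N_0$. Moreover,
\begin{gather}
|A_0|\lesssim\int_r^\infty|u_r||u_t|\,dr'\lesssim r^{-2},\qquad |V_r|\lesssim r|\nabla u|^2,\qquad |U_r|\lesssim|u_r|,\label{coef}\\
|V_t|+|U_t|\lesssim r^{-2}+|u_t|,\qquad |F|\lesssim r^{-2}\big(|\Psi|+r^{1/2}|\nabla u|\big).\label{Fbound}
\end{gather}
In particular, $\|r^2F(t)\|_{L^2(0,\infty)}\lesssim1$.
\end{Lemma}

\begin{proof}
In polar coordinates, equivariance gives
\[
D_jD_j\zeta=D_r^2\zeta+3r^{-1}D_r\zeta+r^{-2}\sum_a(P_uT_a)^2\zeta .
\]
Since $D_rU=0$, we obtain \eqref{schr}. The frame solves $U_r=(\partial_rP_u)U$. The coefficient of this equation and its time derivative are integrable at infinity, so $A_0(t,\infty)=0$. Also $\partial_rA_0=U^{-1}\mathrm{Rm}(u_r,u_t)U$. The bound on $A_0$ then follows from \eqref{basic} and the Cauchy--Schwarz inequality.

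The field $K_a(z)=T_az$ is a Killing field on $N$, with covariant derivative $P_zT_a$. Its second covariant derivative is a curvature term linear in $K_a$, and $|K_a(u)|\le r|\nabla u|$. This gives the bounds on $V_r$ and $V_t$. The remaining bounds follow from $U_t=UA_0+A(u_t,U)$, \eqref{basic} and \eqref{ang}.

Finally, $u(t,0)$ is a fixed point of the action, so the $T_a$ preserve its tangent space. The eigenvalues of $-\sum_aT_a^2$ are eigenvalues of $-\Delta_{S^3}$.
\end{proof}

\section{The a priori estimate}\label{sec:apriori}

We control the solution through the scale-invariant time integral of
\[
\alpha(t)=\|r^{-1}\nabla^2u(t)\|_{L^2}^2+\|r^{-1}u_t(t)\|_{L^2}^2 .
\]

\begin{Lemma}\label{smooth}
There is $\eps>0$ with the following property. If $I\subset[0,T_m)$ is an interval with $|I|\le\eps$, and $\int_{B_1}\cD(u(t))\,dx\le\eps^2$ for $t\in I$, then $\int_I\alpha\,dt\lesssim1$.
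\end{Lemma}

\begin{proof}
We may assume that $I$ is compact, so that the integral is finite. Let $f=|\nabla u|$. By \eqref{basic}, $rf\lesssim\eps$ for $r\le1$. From $\int f^4r\,dr=-2\int f^3f_rr^2\,dr$ we infer
\[
\|r^{-1}f^2\|_{L^2(\R^4)}\lesssim\eps\sqrt\alpha+1 .
\]
The weighted bound for Riesz transforms then gives, for small $\eps$,
\begin{equation}\label{alpha}
\sqrt\alpha\lesssim\|r^{-1}\Psi\|_{L^2(0,\infty)}+1 .
\end{equation}

Fix $t_0\in I$ and put $V_0=V(t_0,0)$. Lemma~\ref{gauge} implies $\int_0^1|V_r|\,dr\lesssim\eps^2$ and $\int_{1/2}^1|V_t|\,dr\lesssim1$. Thus $|V-V_0|\lesssim\eps$ on $I\times(0,1]$. Also $|A_0|\lesssim\eps r^{-2}+1$. Consequently
\[
i\Psi_t+\Psi_{rr}-r^{-2}(\tfrac34+V_0)\Psi=F'+F'',
\]
where $\|rF'\|_{L^2}\lesssim\eps\sqrt\alpha+1$ and $\|F''\|_{L^2}\lesssim1$.

Let $\Psi^l$ be the component of $\Psi$ along an eigenvector of $V_0$ with eigenvalue $k(k+2)$, and let $Y_k$ be a spherical harmonic of degree $k$. Then $\psi=r^{-3/2}\Psi^lY_k$ is bounded in $H^1(\R^4)$ on $I$. Away from the origin it solves the four-dimensional Schr\"odinger equation with the sources corresponding to $F'$ and $F''$. The equation holds in $H^{-1}$, because $C_c^\infty(\R^4\setminus\{0\})$ is dense in $H^1$. Now \eqref{kato} and \eqref{alpha} yield $\int_I\alpha\lesssim1+\eps^2\int_I\alpha$.
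\end{proof}

\begin{Prop}\label{cont}
If $T_m<\infty$, then $\vec u(t)$ does not converge in $L^2$ as $t\to T_m$.
\end{Prop}

\begin{proof}
Suppose that it does. In this proof constants may depend on $u$. By Hardy's inequality, $\cD(u(t))$ converges in $L^1$. After rescaling, Lemma~\ref{smooth} thus gives $\alpha\in L^1(0,T_m)$.

Let $f_j$ be the Euclidean norm of the collection of all factors of weight $j$, and put $X=\|f_5\|_{L^2}$. Sobolev's embedding and interpolation give
\begin{equation}\label{GN}
\|f_j\|_{L^{10/j}}\lesssim\|\vec u\|_{\dot H^{3j/5}}\lesssim X^{j/5},\qquad 1\le j\le5 .
\end{equation}
The orbit of $\vec u$ is precompact in $L^2$, so its high frequencies are uniformly small in $L^2$. For $j\le4$ and any $\delta>0$, the right side of \eqref{GN} can therefore be replaced by $\delta X^{j/5}+C_\delta$. Since $D^3\zeta=\nabla^3(u_t+i\Delta u)+\cR^2_5$, it follows that $X\lesssim1+\|D^3\zeta\|_{L^2}$.

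We claim that
\begin{equation}\label{R7}
\|\cR^3_7\|_{L^2}\lesssim(\alpha+\|f_1\|_{L^\infty}^2)X .
\end{equation}
Products with at least two factors of weight one are covered by \eqref{GN}. The others are bounded by $f_1f_2f_4$, $f_1f_3^2$, $f_1f_2^3$ or $f_2^2f_3$. Integration by parts gives $\int f_3^4\lesssim\int f_2f_4f_3^2$. Using $\|rg\|_{L^\infty}\lesssim\|\nabla g\|_{L^2}$ for radial $g$, we find
\begin{align*}
\|f_3^2\|_{L^2}&\lesssim\|f_2f_4\|_{L^2}\le\sqrt\alpha\,\|rf_4\|_{L^\infty}\lesssim\sqrt\alpha\,X,\\
\|f_2^3\|_{L^2}&\le\sqrt\alpha\,\|rf_2^2\|_{L^\infty}\lesssim\sqrt\alpha\,\|f_2f_3\|_{L^2}\lesssim\sqrt\alpha\,X,\\
\|f_2^2f_3\|_{L^2}&\lesssim\sqrt\alpha\,\|f_3^2+f_2f_4\|_{L^2}\lesssim\alpha X .
\end{align*}
This proves \eqref{R7}.

For $\delta\in(0,1)$, integrating $\partial_rf_1$ over $[\delta,1]$ and $[0,\delta]$ gives
\[
\|f_1\|_{L^\infty}\lesssim1+(\alpha\log\delta^{-1})^{1/2}+\delta\|f_2\|_{L^\infty}.
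\]
Here $\|f_2\|_{L^\infty}\lesssim1+X$. We choose $\delta=(2+X)^{-1}$. By Lemma~\ref{cov} and \eqref{R7}, the function $y=2+\|D^3\zeta\|_{L^2}^2$ satisfies $y'\lesssim(1+\alpha)y\log y$. Hence $X$ is bounded, and so are $\nabla u$ and $u_t$. This contradicts the blow-up criterion of \cite{HLSS}.
\end{proof}

\section{Radiation and limits of rescalings}\label{sec:rad}

If $T_m=\infty$, we put $t_*=\infty$. If $T_m<\infty$, we reverse, translate and rescale time so that $u$ is defined on $(0,1]$ and is singular at $t_*=0$. In both cases we study the limit $t\to t_*$, with $\sigma(t)=\sqrt t$.

Let $t_*=0$. By \eqref{holder} and Lemma~\ref{gauge}, the functions $u$, $\nabla u$ and $U$ converge locally uniformly in $r>0$ as $t\to0$. By \eqref{schr}, $\Psi(t)$ converges weakly in $L^2$. We use these limits as the values at $t=0$. In both cases $r^{-1}\nabla u(0)\in L^2(\R^4)$.

Functions on the ray are extended by zero to $r<0$. Let $S(t)=e^{it\partial_r^2}$ on $L^2(\R)$. We shall often use the asymptotics
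\begin{equation}\label{asym}
S(t)f=|t|^{-1/2}e^{ir^2/4t}\varphi_\pm(r/|t|)+o_{L^2}(1)\qquad\text{as }t\to\pm\infty,
\end{equation}
where $\varphi_\pm$ is a multiple of $\hat f(\pm\,\cdot/2)$, and their analogues in higher dimensions. Fix a smooth function $\chi$ on $\R$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $\Pi^\pm_\kappa$ be the Fourier multipliers with symbols $\chi(\pm\xi/2\kappa)$, and set $\Pi^0_\kappa=1-\Pi_\kappa^+-\Pi_\kappa^-$.

\begin{Lemma}\label{inout}
Let $a,\kappa>0$ with $a\kappa\ge1$. Let $g$ be supported in $[3a,\infty)$, with $\|g\|_{L^2}=1$. For $\pm(t-t_0)\ge0$ set
\[
\ell=2a+\kappa|t-t_0|,\qquad \gamma=S(t-t_0)\Pi^\pm_\kappa g,\qquad \tilde\gamma=\chi(r/\ell)\gamma .
\]
Then $\|\gamma-\tilde\gamma\|_{L^2}\lesssim(\kappa\ell)^{-1}$. Suppose further that $i\Psi_t+\Psi_{rr}=F$ for $r>0$, where $\Psi$ and $F$ are any functions which are locally bounded in time with values in $L^2(r>a/2)$. Then
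\[
\Big|\frac d{dt}\langle\Psi,\tilde\gamma\rangle\Big|\lesssim\big\||F|+r^{-2}|\Psi|\big\|_{L^2(r>\ell/2)} .
\]
\end{Lemma}

\begin{proof}
By scaling and conjugation we may take $\kappa=1$, $t_0=0$ and the upper sign. The kernel of $S(t)\Pi_1^+$ is
\[
k_t(x)=\frac1{2\pi}\int e^{ix\xi-it\xi^2}\chi(\xi/2)\,d\xi .
\]
If $r\le\ell$ and $r'\ge3a$, then $x=r-r'\le t-a$. For such $x$ and $\xi\ge1$ we have $2t\xi-x\gtrsim|x|+t\xi+a$. Each integration by parts in $\xi$ therefore gains a factor $\xi^{-1}(|x|+\ell)^{-1}$. So $|k_t|+|k_t'|\lesssim(|x|+\ell)^{-3}$ there, and $\|\gamma\|_{H^1(-\infty,\ell)}\lesssim\ell^{-2}$.

This proves the first claim. It also shows that $(i\partial_t+\partial_r^2)\tilde\gamma$, which is supported in $[\ell/2,\ell]$, has $L^2$ norm $O(\ell^{-3})$. Testing the equation with $\tilde\gamma$ gives the second claim, first for smooth $g$ and then by density.
\end{proof}

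For our solution $\Psi$, duality and Lemma~\ref{gauge} now yield
\begin{equation}\label{duh}
\big\|\Pi^\pm_\kappa\big(\Psi(t_0)-S(t_0-t_1)\Psi(t_1)\big)\big\|_{L^2(r>3a)}\lesssim(a\kappa)^{-1}\qquad\text{if }\pm(t_1-t_0)\ge0 .
\end{equation}
For $a\kappa<1$ this is trivially true.

We next define the radiation $\Lambda$. If $t_*=0$, let $\Lambda(t)=S(t)\Psi(0)$. If $t_*=\infty$, let $\Lambda(t)=S(t)\Psi_+$, where $\Psi_+$ is the positive frequency part of some weak limit point of $S(-t)\Psi(t)$ as $t\to\infty$. In either case
\begin{equation}\label{Lam}
\lim_{t\to t_*}\|\Lambda(t)\|_{L^2(-\infty,R\sqrt t)}=0\qquad\text{for all }R>0 .
\end{equation}
Put $Z=\Psi-\Lambda$. If $t_n\to t_*$ and $\mu_n=O(\sqrt{t_n})$, then
\begin{equation}\label{high}
\limsup_{n\to\infty}\|\Pi^\pm_{K/\mu_n}Z(t_n)\|_{L^2(r>3a\mu_n)}\lesssim(aK)^{-1}\qquad\text{for all }a,K>0 .
\end{equation}
For $t_*=0$ this follows from \eqref{duh} with $t_1=1$ and $t_1=0$, since $K/\mu_n\to\infty$. For $t_*=\infty$ and the upper sign, let $t_1\to\infty$ in \eqref{duh}. For the lower sign take $t_1=0$. By \eqref{asym}, $\|S(t)\Pi_\kappa^-\Psi(0)\|_{L^2(r>0)}\to0$. This convergence is uniform in $\kappa$, because the functions $\Pi^-_\kappa\Psi(0)$ form a precompact set.

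We call a sequence $(t_n,\mu_n)$ \emph{admissible} if $t_n+\mu_n^2\to t_*$ and either $t_n=0$ for all $n$, or $\mu_n^2\le t_n$ for all $n$. We set $I=(0,\infty)$ in the first case and $I=[0,\infty)$ in the second. If $\mu_n^2/t_n\to0$, we take $I=\R$ instead. Let
\[
u_n(t,x)=u(t_n+\mu_n^2t,\mu_nx),
\]
and let $\Psi_n,F_n,\Lambda_n,Z_n,U_n,\nu_n$ be the corresponding rescalings. Local convergence always refers to compact subsets of $\{r>0\}$.

\begin{Lemma}\label{limits}
Every admissible sequence has a subsequence and a limit $(v,\Psi_v)$ with the following properties.
\begin{itemize}
\item[(i)] $(u_n,\nabla u_n)\to(v,\nabla v)$ locally uniformly for $t\in\bar I$ and $r>0$. If $s_n\to s$ in $\bar I$, then $\Psi_n(s_n)\rightharpoonup\Psi_v(s)$ in $L^2$.
\item[(ii)] If $s_n\to s$ in $I$, then $(\Psi_n,\partial_tu_n,\nabla^2u_n)(s_n)\to(\Psi_v,v_t,\nabla^2v)(s)$ in $L^2_{loc}$, and
\begin{equation}\label{high2}
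\limsup_{n\to\infty}\|(1-\Pi_K^0)(\chi Z_n(s_n))\|_{L^2}\lesssim K^{-1}.
\end{equation}
\item[(iii)] The limit does not radiate: for all $\varphi\in L^2(0,\infty)$ and both signs,
\begin{equation}\label{NR}
\lim_{\ell\to\infty}\ \sup_{t\in I}\big|\big\langle\Psi_v(t),\ell^{-1/2}e^{\pm ir^2/4\ell}\varphi(r/\ell)\big\rangle\big|=0 .
\end{equation}
\item[(iv)] If $v$ is independent of $t\in[0,1]$, then $v(0)$ is constant or a bubble.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (i) and the locally uniform convergence of $U_n$ follow from the Arzel\`a--Ascoli theorem, using \eqref{basic}, \eqref{holder} and Lemma~\ref{gauge}.

Let $s_n\to s$ in $I$. For fixed $K$ the sequence $\Pi^0_KZ_n(s_n)$ is bounded in $H^1$. By \eqref{Lam} and \eqref{high}, $\Psi_n(s_n)$ is thus precompact in $L^2_{loc}$, and so it converges there. The velocities and tension fields then converge locally, and so does $\nu_n$ by (i). By equivariance the same holds for $\nabla^2u_n$. Estimate \eqref{high2} follows from \eqref{high}, since $[\Pi^0_K,\chi]$ has norm $O(K^{-1})$ on $L^2$.

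Passing to the weak limit in \eqref{high} gives $\|\Pi_K^\pm\Psi_v(t)\|_{L^2(r>3a)}\lesssim(aK)^{-1}$ for $t\in I$. It suffices to prove \eqref{NR} for $\varphi\in C_c^\infty(c,\infty)$ with $c>0$. The test function is then supported in $r>c\ell$. By \eqref{asym}, applying $\Pi^\pm_{c/8}$ changes it by $o(1)$. This proves (iii).

In case (iv), let $Q=v(0)$. By (i) and (ii) we can pass to the limit in the weak form of \eqref{eq}. So $\int\Delta Q\cdot\Delta(P_Q\varphi)\,dx=0$ for test functions $\varphi$ supported away from the origin. Since $\nabla^2Q\in L^2$ and $\nabla Q\in L^4$, a logarithmic cutoff removes this restriction. Then $Q$ is smooth by \cite{Wang}.
\end{proof}

\section{The self-similar scale}\label{sec:ss}

The next proposition takes the place of finite speed of propagation. It assumes nothing about the energy which concentrates at the origin.

\begin{Prop}\label{vanish}
Let $(v,\Psi_v)$ be a limit as in Lemma~\ref{limits}. If $v(0)$ is constant and $\Psi_v(0)=0$, then $v$ is constant and $\Psi_v=0$ on $\bar I$.
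\end{Prop}

\begin{proof}
We treat $t\ge0$. If $I=\R$, negative times follow by time reversal and conjugation. In this proof we write $\Psi=\Psi_v$ and $F=i\Psi_t+\Psi_{rr}$. By the strong local convergence, $F$ obeys the bound in \eqref{Fbound} with $v$ in place of $u$.

We first eliminate $\nabla v$ from this bound. The point $q=v(0)$ is fixed by the action. By \eqref{ang}, the function $d=v-q$ on the ray satisfies
\[
|d|\le r^{-3/2}\int_0^t|\Psi(t',r)|\,dt',\qquad |d_{rr}|\lesssim r^{-3/2}|\Psi|+r^{-1}|d_r|+r^{-2}|d| .
\]
On $[1,2]$, interpolation absorbs the term $d_r$ and gives
\[
\|d\|_{C^1}\lesssim\|d\|_{W^{2,1}}\lesssim\|\Psi\|_{L^1}+\|d\|_{L^1}.
\]
By scaling we obtain
\begin{equation}\label{nonlocal}
r^{1/2}|\nabla v|\lesssim\int_1^2(|\Psi|+W)(t,\vartheta r)\,d\vartheta,\qquad W(t,r):=r^{-2}\int_0^t|\Psi(t',r)|\,dt' .
\end{equation}

Now apply the pseudoconformal transformation
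\[
s=\frac t{1+t},\qquad y=\frac r{1+t},\qquad \Phi(s,y)=(1+t)^{1/2}e^{-ir^2/4(1+t)}\Psi(t,r).
\]
The function $H=i\Phi_s+\Phi_{yy}$ satisfies $|H|=(1+t)^{5/2}|F|$. Thus $\Phi(s)$ and $y^2H(s)$ are bounded in $L^2(0,\infty)$ for $0<s<1$. We have $\Phi(s)\rightharpoonup0$ as $s\to0$ by assumption, and as $s\to1$ by \eqref{NR}. The equation therefore still holds when $\Phi$ and $H$ are extended by zero to $s\in\R$.

For a function $X(t,r)$ define
\[
[X](y)^2=\int_0^\infty|X(t,(1+t)y)|^2\frac{dt}{1+t}=\int_y^\infty|X(r/y-1,r)|^2\frac{dr}r .
\]
Then $\|\Phi(\cdot,y)\|_{L^2}=[\Psi](y)$ and $\|H(\cdot,y)\|_{L^2}=y^{-2}[r^2F](y)$. The substitution $t'=r/y'-1$ gives
\[
W(r/y-1,r)=\frac1r\int_y^r|\Psi(r/y'-1,r)|\frac{dy'}{y'^2}.
\]
Hence $[W](y)\le\int_y^\infty[\Psi](y')\,y'^{-3}dy'$ by Minkowski's inequality. Together with \eqref{Fbound} and \eqref{nonlocal}, this shows
\[
\|H(\cdot,y)\|_{L^2}\lesssim(y^{-2}+y^{-4})\operatorname*{ess\,sup}_{y'\ge y}\|\Phi(\cdot,y')\|_{L^2}.
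\]
Lemma~\ref{ucp} yields $\Phi=0$. So $\Psi=0$, and in particular $v_t=0$.
\end{proof}

We call a sequence $(t_n,\mu_n)$ with $\mu_n^2\le t_n\to t_*$ a \emph{neck} if $\cD(u_n(0))\to0$ in $L^1_{loc}(\R^4\setminus\{0\})$.

\begin{Corollary}\label{neck}
\begin{itemize}
\item[(i)] There is a free wave $w$ satisfying \eqref{exterior}. For every $t_n\to t_*$, the sequence $(t_n,\sqrt{t_n})$ is a neck. Moreover,
\[
\lim_{t\to t_*}E(u(t);B_{\sqrt t})=E_c:=E(u)-E(w).
\]
\item[(ii)] For a neck we have, uniformly in $t\in[0,2]$,
\[
\cD(u_n(t))\to0\ \text{ in }L^1_{loc}(\R^4\setminus\{0\}),\qquad E(u_n(t);B_1)-E(u_n(0);B_1)\to0 .
\]
\end{itemize}
\end{Corollary}

\begin{proof}
Proposition~\ref{vanish} applies to every limit of a neck. It also applies to every limit of an admissible sequence $(0,\mu_n)$, because $\Psi(0)$ and $r^{-1}\nabla u(0)$ are square integrable and $\mu_n$ tends to $0$ or $\infty$. In both cases $\cD(u_n(t))\to0$ locally, uniformly on compact subsets of $I$. This gives the first claim in (ii) and shows that $(t_n,\sqrt{t_n})$ is always a neck.

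In both cases we also use the equation
\[
(i\partial_t+\partial_r^2)(\chi Z_n)=\chi F_n+2(\chi'Z_n)_r-\chi''Z_n .
\]
For $t>0$, the functions $F_n(t)$ and $Z_n(t)$ tend to zero in $L^2_{loc}$, and $r^2F_n$ is bounded in $L^2$. After applying $\Pi^0_K$, the right side thus tends to zero in $L^1(0,T;L^2)$ for every $T$. Hence
\begin{equation}\label{low}
\sup_{0\le t\le T}\big\|\Pi_K^0\big(\chi Z_n(t)-S(t)(\chi Z_n(0))\big)\big\|_{L^2}\to0 .
\end{equation}

Consider a neck. By \eqref{high2}, we may drop $\Pi_K^0$ from \eqref{low}. With \eqref{Lam} it follows that $\chi\Psi_n(t)=S(t)(\chi\Psi_n(0))+o(1)$. So $\|\Psi_n(t)\|_{L^2(r>1)}$ is constant on $[0,2]$ up to $o(1)$. The local vanishing and \eqref{holder} give $\nu_n(t)-\nu_n(0)\to0$ in $L^2(|x|>1)$, uniformly on $[0,2]$. Conservation of energy now proves (ii).

For $(0,\mu_n)$ we have $\chi Z_n(0)\to0$ in $L^2$. Indeed, $Z(0)=0$ if $t_*=0$, and $\mu_n\to\infty$ otherwise. By \eqref{low} and \eqref{high2}, $\chi Z_n(\delta^{-2})\to0$ for every $\delta>0$. Treating $\nu$ as before, we arrive at
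\[
\|\Psi(t)-\Lambda(t)\|_{L^2(r>\delta\sqrt t)}+\|\nu(t)-\nu(0)\|_{L^2(|x|>\delta\sqrt t)}\to0\qquad\text{as }t\to t_* .
\]
If $t_*=0$, the convergence of $U$ shows that $\|u_t+i\Delta u-f\|_{L^2(|x|>\delta\sqrt t)}\to0$ for some $f\in L^2(\R^4)$ independent of $\delta$. We let $w$ be the free wave given by $e^{it\Delta}f$.

If $t_*=\infty$, the term $\nu(0)$ can be dropped. Since $\frac d{dt}\|\nabla u\|_{L^2}^2\le2E(u)$, we have
\[
|U(t,r)-\mathrm{id}|\lesssim\int_r^\infty|u_r|\,dr'\lesssim r^{-1}\big(\|\nabla u_0\|_{L^2}+\sqrt t\big).
\]
So $U(t,ty)\to\mathrm{id}$ for each $y>0$. By \eqref{asym}, there is $\varphi\in L^2(\R^4)$ with
\[
u_t+i\Delta u=t^{-2}e^{i|x|^2/4t}\varphi(x/t)+o(1)\qquad\text{in }L^2(|x|>\delta\sqrt t).
\]
The right side equals $e^{it\Delta}f+o(1)$ for some $f\in L^2$, which defines $w$.

In both cases $E(w(t);B_{\sqrt t})\to0$, and the formula for $E_c$ follows.
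\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to describe the energy inside a neck. We first show that it cannot be small without being zero.

\begin{Lemma}\label{gap}
There is $\eps_1>0$ such that no neck satisfies $\lim_nE(u(t_n);B_{\mu_n})\in(0,\eps_1)$.
\end{Lemma}

\begin{proof}
Let $E_1>0$ be the limit. Let $\bar u_n(t)$ be the mean of $u_n(t)$ over $B_2\setminus B_1$. We apply Hardy's inequality to $\nabla(\eta(u_n-\bar u_n))$, and use Poincar\'e's inequality on this annulus. By Corollary~\ref{neck}(ii) we obtain $\int_{B_1}\cD(u_n(t))\lesssim E_1+o(1)$ on $[0,2]$.

If $E_1$ is small, Lemma~\ref{smooth} bounds $\int_0^\eps\alpha_n\,dt$ uniformly in $n$, where $\alpha_n$ belongs to $u_n$. But Corollary~\ref{neck}(ii) also gives $\alpha_n(t)\gtrsim\delta^{-2}(E_1+o(1))$ for every $\delta>0$. This is a contradiction.
\end{proof}

Let $X=\eta(x/R)x$. Testing \eqref{eq} with the tangent field $X^j\partial_ju$ gives
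\begin{align*}
\frac d{dt}\int u_t\cdot X^j\partial_ju\,dx
&=\frac12\int\operatorname{div}X\,(|\Delta u|^2-|u_t|^2)\,dx\\
&\quad-\int\Delta u\cdot(2\partial_kX^j\partial_j\partial_ku+\Delta X^j\partial_ju)\,dx .
\end{align*}
On $B_R$ the terms containing $\Delta u$ cancel, because the dimension is four. Thus
\begin{equation}\label{virial}
\Big|\frac d{dt}\int u_t\cdot X^j\partial_ju\,dx+2\int_{B_R}|u_t|^2dx\Big|\lesssim\int_{B_{2R}\setminus B_R}\cD(u)\,dx .
\end{equation}

We say that a neck $(t_n,\mu_n)$ is \emph{quiet} if, for all scales $\lambda_n\le\mu_n$, every limit $v$ of a subsequence of $(t_n,\lambda_n)$ is independent of $t\in[0,1]$.

\begin{Lemma}\label{good}
For every neck there are sets $\cG_n\subset[t_n,t_n+\mu_n^2]$ with $\mu_n^{-2}|\cG_n|\to1$ and the following property. If $t_n'\in\cG_n$, then $(t_n',\mu_n)$ is a quiet neck and $\|u_t(t_n')\|_{L^2(B_{\mu_n})}\to0$.
\end{Lemma}

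\begin{proof}
The functions $\partial_tu_n(t)$ are bounded in $L^2$ and tend to zero locally. Hence they tend to zero in $L^1(B_2)$, uniformly on $[0,2]$. Let $k_n(t)=\int_{B_1}|\partial_tu_n|^2dx$. Then \eqref{virial} and \eqref{basic} show that $\delta_n^2:=\int_0^2k_n\,dt\to0$.

Let $\cG_n$ consist of the times $t_n+\mu_n^2s$ for which $s\in[0,1]$ and
\[
\frac1h\int_s^{s+h}k_n\,dt\le\delta_n\qquad\text{for all }h\in(0,1].
\]
The Hardy--Littlewood maximal inequality gives $\mu_n^{-2}|\cG_n|\to1$. Letting $h\to0$ gives $k_n(s)\le\delta_n$. By Corollary~\ref{neck}(ii), $(t_n',\mu_n)$ is a neck, and its limits at scales $\lambda_n\sim\mu_n$ are constant. If $\lambda_n/\mu_n\to0$, the choice $h=\lambda_n^2/\mu_n^2$ shows that $v_t=0$ on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a) and (b)]
Assertion \eqref{exterior} is contained in Corollary~\ref{neck}. If $E_c=0$, then $\vec u(t)-\vec w(t)\to0$ in $L^2$. Proposition~\ref{cont} excludes $T_m<\infty$, so $u$ scatters.

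Let $E_c>0$. Corollary~\ref{neck} and Lemma~\ref{good} provide a quiet neck $(t_n,\mu_n)$ with $\mu_n\sim\sqrt{t_n}$ and $E(u(t_n);B_{\mu_n})\to E_c$. Choose $\lambda_n<\mu_n$ with
\[
E(u(t_n);B_{\lambda_n})=\tfrac12\min(E_c,\eps_1),
\]
and pass to a limit $v$ of $(t_n,\lambda_n)$. Since $v_t(0)=0$, Lemma~\ref{gap} shows that $v(0)$ is not constant. So $Q=v(0)$ is a bubble, $\lambda_n/\mu_n\to0$ and $E(Q)\le E_c$. This proves (a).

For (b) we show that there are no radial bubbles. Write $Q(x)=c(\log|x|)$. The equation becomes $c''''-4c''\perp T_cN$. Hence $c'\cdot c'''-\frac12|c''|^2-2|c'|^2$ is constant, and the constant is zero because $Q$ is smooth at the origin. It follows that $(|c'|^2)''=3|c''|^2+4|c'|^2\ge0$. By Hardy's inequality, $|c'|^2$ is integrable on $\R$. Being convex, it vanishes.
\end{proof}

From now on we assume that $SU(2)$ has finitely many fixed points in $N$. Choose a smooth tangent field $Y$ on $N$ with $Y(z)=P_z(z-q)$ near each fixed point $q$, and put
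\[
\cB(u)=\Delta u\cdot\Delta(Y(u)).
\]
Where $r|\nabla u|$ is small, \eqref{ang} shows that $u$ is close to a fixed point $q$. There we have $\Delta(Y(u))=\tau+O(|u-q||\tau|+|\nabla u|^2)$. So there is $\eps_2>0$ such that
\begin{equation}\label{coerc}
\tfrac12|\Delta u|^2\le\cB(u)+C|\nabla u|^4\qquad\text{wherever }r|\nabla u|\le\eps_2 .
\end{equation}
For a bubble $Q$, testing with $Y(Q)$ and a logarithmic cutoff gives $\int\cB(Q)\,dx=0$. Also $\|r\nabla Q\|_{L^\infty}+\|\nabla Q\|_{L^4}\lesssim E(Q)^{1/2}$. If $E(Q)$ is small, \eqref{coerc} thus yields $E(Q)\lesssim E(Q)^2$. The energies of bubbles are therefore bounded away from zero.

Consider a quiet neck with $E(u(t_n);B_{\mu_n})\to E_1$. Passing repeatedly to subsequences, we select pairwise separated scales at which the limits are bubbles. Here two sequences are \emph{separated} if their ratio tends to $0$ or $\infty$. By the lower bound just proved, the process stops. We obtain bubbles $Q^1,\dots,Q^J$ at scales $\lambda_{1,n}\ll\dots\ll\lambda_{J,n}\ll\mu_n$, and
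\begin{equation}\label{rest}
\text{$(t_n,\lambda_n)$ is a neck whenever $\lambda_n\le\mu_n$ is separated from all $\lambda_{j,n}$.}
\end{equation}
The same is true along any subsequence. Let
\[
\Omega_{n,R}=B_{\mu_n}\setminus\bigcup_j\{\lambda_{j,n}/R<r<R\lambda_{j,n}\}.
\]
By \eqref{rest} and a diagonal argument, $\sup_{\Omega_{n,R}}r|\nabla u(t_n)|$ tends to zero as first $n\to\infty$ and then $R\to\infty$. By \eqref{basic}, so does $\int_{\Omega_{n,R}}|\nabla u(t_n)|^4$. On the removed annuli the convergence to the bubbles is strong. Thus \eqref{coerc} implies
\begin{equation}\label{defect}
\begin{aligned}
0\le E_1-\sum_jE(Q^j)&=\lim_{R\to\infty}\lim_{n\to\infty}E(u(t_n);\Omega_{n,R})\\
&\le\liminf_{n\to\infty}\int_{B_{\mu_n}}\big(\cB(u)+\tfrac12|u_t|^2\big)(t_n)\,dx .
\end{aligned}
\end{equation}
If $E_1=\sum_jE(Q^j)$, it follows that
\begin{equation}\label{inner}
\Big\|\vec u(t_n)-\sum_j\vec Q^{\,j}_{\lambda_{j,n}}\Big\|_{L^2(B_{\mu_n})}\to0 .
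\end{equation}

\begin{Lemma}\label{identity}
The sets in Lemma~\ref{good} can be chosen so that $\int_{B_{\mu_n}}\cB(u(t_n'))\,dx\to0$ whenever $t_n'\in\cG_n$. In particular, for every neck each limit point of $E(u(t_n);B_{\mu_n})$ is a finite sum of energies of bubbles.
\end{Lemma}

\begin{proof}
The functions $\beta_n(s)=\int_{B_1}\cB(u_n(s))\,dx$ are uniformly bounded. Testing \eqref{eq} with $\eta Y(u_n)$ gives
\[
\frac d{dt}\int\eta\,\partial_tu_n\cdot Y(u_n)=\int\eta\,\partial_tu_n\cdot dY(u_n)\partial_tu_n-\int\Delta u_n\cdot\Delta(\eta Y(u_n)).
\]
By Corollary~\ref{neck}(ii) and the proof of Lemma~\ref{good}, we deduce $\int_0^1\beta_n\,ds\to0$. On the other hand, \eqref{defect} applies to subsequences of $(t_n',\mu_n)$ for any $t_n'\in\cG_n$. So the negative part of $\beta_n$ tends to zero uniformly at these times. Therefore $\beta_n\to0$ in $L^1(0,1)$, and it suffices to remove from $\cG_n$ a set of vanishing relative measure. The last claim follows from \eqref{defect} and Corollary~\ref{neck}(ii).
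\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c) and (d)]
Apply Lemma~\ref{identity} to $t_n=\mu_n^2=2^{\pm n}\to t_*$, and let $\cG=\bigcup_n\cG_n$. This set has density one at $t_*$. Along any sequence in $\cG$ tending to $t_*$, the right side of \eqref{defect} vanishes. Then \eqref{inner} and \eqref{exterior} give (c).

In the corotational case all bubbles have energy $32\pi^2$. We show in Proposition~\ref{rigid} below that all limits with $I=\R$ are static. Hence $(t_n,\sqrt{t_n})$ is a quiet neck for \emph{every} sequence $t_n\to t_*$. Extract its bubbles as above, and suppose that $E_c>\sum_jE(Q^j)$.

Then one of the $J+1$ components of $\Omega_{n,R}$ carries a limiting energy $E''>0$. Let $E'$ be the limiting energy inside its inner boundary. Choose $E_1\in(E',E'+E'')\setminus32\pi^2\mathbb Z$ and radii $\lambda_n$ with $E(u(t_n);B_{\lambda_n})=E_1$. These radii are separated from all $\lambda_{j,n}$, so they form a neck by \eqref{rest}. This contradicts Lemma~\ref{identity}.

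Thus $E_c=32\pi^2J$, and every sequence $t_n\to t_*$ has a subsequence with a decomposition as in (c), always with the same $J$. For an ordered $J$-tuple $\mathbf Q$ of maps from \eqref{stereo}, let $d_{\mathbf Q}(t)$ be the infimum over the scales of the expression in (d). These finitely many functions are continuous, and $\min_{\mathbf Q}d_{\mathbf Q}(t)\to0$. Two of them cannot tend to zero along a common sequence, since the weak limits of rescalings of $\vec u-\vec w$ determine the ordered tuple. By connectedness, $d_{\mathbf Q}(t)\to0$ for a single $\mathbf Q$. This proves (d).
\end{proof}

\section{Rigidity of corotational limits}\label{sec:rigid}

Let $u$ be corotational, and let $\cL$ be the set of limits from Lemma~\ref{limits} with $I=\R$. The following result completes the proof of Theorem~\ref{main}.

\begin{Prop}\label{rigid}
Every $v\in\cL$ is independent of time.
\end{Prop}

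\begin{proof}
\textit{Step 1: The size of the core.}
The set $\cL$ is invariant under time translations and scaling. Moreover, any sequence $v(s_k+R_k^2t,R_kx)$ has a subsequence which converges to an element of $\cL$ as in Lemma~\ref{limits}(i). To see this, use the admissible sequence $(t_{n_k}+\mu_{n_k}^2s_k,\mu_{n_k}R_k)$, where $n_k$ increases fast enough.

If $s_k=0$ and $R_k\to\infty$, the limit has trivial data and is constant by Proposition~\ref{vanish}. Hence $r|\nabla v|\to0$ as $r\to\infty$, uniformly for $|t|\le Cr^2$ with any fixed $C$.

Write $v$ as in \eqref{corot} with a continuous angle $\phi$. Then $\phi(t,\infty)\in\pi\mathbb Z$ is independent of $t$. Subtracting it changes at most the sign of $v$, so we assume $\phi(t,\infty)=0$. Since $\int|\phi_r\sin\phi|\,dr\lesssim1$, we have $|\phi|\lesssim1$. Put
\[
h=|\phi|+r|\phi_r|,\qquad
m(t,R)^2=\int_R^{2R}\Big(\phi_t^2+\phi_{rr}^2+\frac{\phi_r^2}{r^2}+\frac{\phi^2}{r^4}\Big)r^3dr .
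\]
Then $h\lesssim m(t,R)\lesssim1$ on $[R,2R]$, and
\begin{equation}\label{hsmall}
\lim_{|t|\to\infty}\ \sup_{r\ge\delta\sqrt{|t|}}h(t,r)=0\qquad\text{for all }\delta>0 .
\end{equation}
For a small constant $\eps_0\in(0,1)$, fixed in Step 3, define
\[
\rho(t)=\sup\{r:h(t,r)>\eps_0\},\qquad M(t,R)=\sup_{t'\in\R}\frac{\rho(t')}{(R^2+|t-t'|)^{1/2}},
\]
where $\sup\emptyset=0$. The function $\rho$ is locally bounded and $\rho(t)=o(\sqrt{|t|})$. So $M$ is finite, and $M(t,R)$ decreases to zero as $R\to\infty$. From the definition,
\begin{equation}\label{Mslow}
\rho(t)\le M(0,1)\jt^{1/2},\qquad M(t,R)\le M(0,1)\max\big(1,\jt^{1/2}/R\big).
\end{equation}

\smallskip
\textit{Step 2: Duhamel formulas without radiation.}
We regard $z=\phi/r$ as a radial function of $y\in\R^6$. In terms of $z$, equation \eqref{eq} reads $z_{tt}+\Delta^2z=\Gamma$ with
\begin{align*}
r\Gamma&=6\Big(\phi_r^2-\frac{\sin^2\phi}{r^2}\Big)\Big(\phi_{rr}+\frac{\phi_r}r\Big)-\frac{3\sin2\phi}{r^2}\phi_r^2+\frac{9(2\phi-\sin2\phi)}{2r^4},
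\end{align*}
cf.\ \cite[Section 2]{Cooper}. The equation passes to the limit $v$ for $r>0$. Since $|\Gamma|\lesssim r^{-5}h^2(h+r^2|\phi_{rr}|)$, we have
\begin{equation}\label{shell}
\int_{R<|y|<2R}|\Gamma(t,y)|\,dy\lesssim R\,m(t,R)\sup_{[R,2R]}h(t)^2\lesssim R\,m(t,R)^3 .
\end{equation}
So $\Gamma$ is locally integrable. As $|z|\lesssim1/r$, cutting off at radius $\delta$ produces an error $O(\delta)$, and the equation holds across $y=0$.

Let $f$ be a radial Schwartz function on $\R^6$, and let $f^*$ be $f$ or $\Delta^{-1}f$. Then $f^*\in L^2$, and
\begin{equation}\label{kernel}
|e^{it\Delta}f^*|\le C_f\,\cK,\qquad\text{where }\cK(t,y)=\jt^{-1}\big(\jt+|y|^2\big)^{-1}.
\end{equation}
Indeed, by stationary phase the piece at dyadic frequency $\kappa$ is bounded by
\[
C_{f,j}\,\kappa^4\langle\kappa\rangle^{-j}\langle\kappa^2t\rangle^{-3}\big\langle\kappa|y|/\langle\kappa^2t\rangle\big\rangle^{-j}
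\]
for every $j$, and these bounds sum to \eqref{kernel}. By \eqref{shell}, $\int\cK|\Gamma|\,dy\lesssim\jt^{-3/2}$.

Set $\Psi'=r^{5/2}(z_t+i\Delta z)$. The vector $\partial_\phi$ is parallel along the ray, so $\Psi_v$ may be viewed as a scalar function, and $|\Psi'-\Psi_v|\lesssim r^{-1/2}|\phi|^3$. By \eqref{hsmall} and \eqref{basic}, this difference tends to zero in $L^2(r>\sqrt{|t|})$ as $|t|\to\infty$. We claim that
\[
\big\langle(z_t+i\Delta z)(t),e^{\pm it\Delta}f^*\big\rangle\to0\qquad\text{as }|t|\to\infty .
\]
For the region $|y|>\sqrt{|t|}$ this follows from \eqref{NR} and the six-dimensional form of \eqref{asym}. On the complement, $z_t+i\Delta z$ has $L^1$ norm $O(|t|^{3/2})$, while the test function is $O(t^{-2})$. The claim follows.

We now test the equation for $z$ with $e^{it\Delta}f$ and with $\Delta^{-1}\sin(t\Delta)f$. By the claim, the boundary terms at infinity vanish. We obtain
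\begin{equation}\label{weak}
|\langle(z_t+i\Delta z)(0),f\rangle|+|\langle z(0),f\rangle|\le C_f\iint\cK|\Gamma|\,dy\,dt
\end{equation}
and, since $\Gamma$ is real,
\begin{equation}\label{orth}
\int_\R\int_{\R^6}\Gamma\,e^{\pm it\Delta}f\,dy\,dt=0 .
\end{equation}

\smallskip
\textit{Step 3: Decay outside the core.}
We prove
\begin{equation}\label{tail}
m(t,R)\lesssim M(t,R),\qquad \iint\cK|\Gamma|\,dy\,dt\lesssim M(0,1).
\end{equation}
The function $\Psi'$ solves $i\Psi'_t+\Psi'_{rr}=\frac{15}4r^{-2}\Psi'+ir^{5/2}\Gamma$. Both terms on the right are $O(R^{-2}m(t,R))$ in $L^2(R,2R)$. Apply Lemma~\ref{inout} with $t_0=0$, $a=1/3$ and $\kappa=K\ge3$. As in Step 2, $\langle\Psi',\tilde\gamma\rangle\to0$ as $t\to\pm\infty$. With $\chi_1=\chi(3\,\cdot/2)$ we therefore get
\[
\|\Pi_K^\pm(\chi_1\Psi'(0))\|_{L^2(r>1)}\lesssim K^{-1}\sup\{m(t,R):R\ge\jt/3\}.
\]
The values of $\Pi^0_K(\chi_1\Psi'(0))$ on $[1,2]$ are pairings as in \eqref{weak}, with $f$ in a bounded set of Schwartz functions depending on $K$. Moreover, $m(0,1)$ is controlled by $\|\Psi'(0)\|_{L^2(1,2)}$ and two fixed pairings $\langle z(0),f\rangle$, which detect the radial harmonic functions $1$ and $r^{-4}$. Altogether,
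\begin{equation}\label{key}
m(0,1)\le CK^{-1}\sup\{m(t,R):R\ge\jt/3\}+C_K\iint\cK|\Gamma|\,dy\,dt .
\end{equation}
The constants do not depend on $\eps_0$. The inequality also holds for all translates and rescalings of $v$.

For $\iota>0$ let $\Theta=\sup m/(M^{1/2}+\iota)$, which is finite. Where $M\ge1$, this quotient is bounded by a constant. Any other point can be moved to $(0,1)$, and then $M_0:=M(0,1)<1$. We split the integral at $|y|=2\rho(t)$ and use \eqref{shell} and \eqref{Mslow}. This gives
\[
\int\cK|\Gamma|\,dy\lesssim\jt^{-3/2}\big(M_0+\eps_0^2\,\Theta\,(M_0^{1/2}+\iota)\big).
\]
In the supremum in \eqref{key} we have $M\le3M_0$. Hence $\Theta\le(CK^{-1}+C_K\eps_0^2)\Theta+C_K$. We fix $K$ large, then $\eps_0$ small, and let $\iota\to0$. It follows that $m\lesssim M^{1/2}$.

The right side of \eqref{shell} is now at most $CR\min(1,M)^{3/2}$. Summing over dyadic $R$ with \eqref{Mslow} gives $\int\cK|\Gamma|\,dy\lesssim M_0\jt^{-3/2}$. This is the second bound in \eqref{tail}. The first one follows by repeating the absorption argument with $\sup m/(M+\iota)$.

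\smallskip
\textit{Step 4: If $\rho$ is bounded, then $v$ is static.}
By scaling we may assume $\rho\le1$. Then $m(t,R)\lesssim1/R$, and so
\[
\int_{|x|>R}\cD(v)\,dx\lesssim R^{-2},\qquad \|r\nabla v\|_{L^2(B_{2R})}\lesssim R .
\]
Integrate \eqref{virial} for $u_n$ over $[t_1,t_2]$ and let $n\to\infty$. The boundary terms converge by Lemma~\ref{limits} and \eqref{basic}. Using Fatou's lemma for the kinetic term, we get
\[
\int_{t_1}^{t_2}\|v_t\|_{L^2}^2\,dt\lesssim R\big(\|v_t(t_1)\|_{L^2}+\|v_t(t_2)\|_{L^2}\big)+(t_2-t_1)R^{-2}.
\]
Let $k(T)=\int_{-T}^T\|v_t\|_{L^2}^2\,dt$. Average over $-t_1,t_2\in[T,2T]$ and take $R=a\sqrt T$. Then
\[
k(T)\lesssim a\big(k(2T)-k(T)\big)^{1/2}+a^{-2}\qquad\text{for all }a>0 .
\]
Optimizing in $a$ gives $k(2T)\ge k(T)+c\,k(T)^3$. If $k(T)>0$ for some $T$, then $k(2^jT)$ grows doubly exponentially in $j$. This contradicts $k(T)\lesssim T$. Hence $v_t=0$.

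\smallskip
\textit{Step 5: The coefficient of the tail.}
Let $\theta$ be a real Schwartz function such that $\hat\theta$ has compact support and equals $1$ near the origin. Define
\[
b(t_0,R)=R^{-2}\iint\Gamma(t,y)\,\theta\Big(\frac{t-t_0}{R^2}\Big)\eta\Big(\frac yR\Big)dy\,dt .
\]
By \eqref{tail} and scaling,
\begin{equation}\label{b1}
|b(t_0,R)|\lesssim R\,M(t_0,R),\qquad|\partial_{t_0}b(t_0,R)|\lesssim R^{-1}M(t_0,R).
\end{equation}
We claim the quadratic bound
\begin{equation}\label{b2}
|b(t_0,R)-b(t_0,R')|\lesssim R\,M(t_0,R)^2\qquad\text{for }R\le R'\le2R .
\end{equation}
We may take $t_0=0$ and $R=1$. The Fourier transform of $\vartheta(t)=\theta(t)-R'^{-2}\theta(t/R'^2)$ has compact support in $\R\setminus\{0\}$. With the normalized measure $d\xi$ on $S^5$, put
\[
\Xi(t,y)=\frac1{2\pi}\int_\R\int_{S^5}\hat\vartheta(\omega)\,e^{i\omega t+i\sqrt{|\omega|}\,y\cdot\xi}\,d\xi\,d\omega .
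\]
This function has the form $e^{it\Delta}f_++e^{-it\Delta}f_-$ with radial Schwartz functions $f_\pm$. So $\iint\Gamma\,\Xi=0$ by \eqref{orth}. Also $\Xi(t,0)=\vartheta(t)$, $\nabla\Xi(t,0)=0$ and $|\nabla^2\Xi|\lesssim\jt^{-3}$. Together with \eqref{kernel}, these facts give
\[
\big|\theta(t)\eta(y)-R'^{-2}\theta(t/R'^2)\eta(y/R')-\Xi(t,y)\big|\lesssim\cK(t,y)\min\big(1,|y|^2/\jt\big).
\]
By \eqref{shell}, \eqref{tail} and \eqref{Mslow}, the integral of $|\Gamma|$ over $|y|\sim2^j$ is at most
\[
C\,2^jM(0,1)^2\max(1,4^{-j}\jt).
\]
Summing over $j\in\mathbb Z$ and integrating in $t$ proves \eqref{b2}.

For the static solution $\phi=\pm2\arctan(\lambda/r)$ we have $\partial_r\Delta z\sim\pm32\lambda r^{-5}$ at infinity. Therefore
\begin{equation}\label{b3}
\lim_{R\to\infty}|b(0,R)|=\Big|\int_{\R^6}\Delta^2z\,dy\Big|=32\pi^3\lambda .
\end{equation}

\smallskip
\textit{Step 6: $\rho$ is bounded.}
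We may assume $\rho\not\equiv0$. Let $L_k\to\infty$ be any sequence. Choose times $s_k$ such that
\[
\rho_k:=\rho(s_k)\ge\tfrac12M(0,L_k)R_k,\qquad\text{where }R_k=(L_k^2+|s_k|)^{1/2}.
\]
Then $\rho_k/R_k\le M(0,L_k)\to0$. For $|t_0|\le|s_k|$ we have
\begin{equation}\label{pick}
\rho(t)\le2\rho_k\big(1+|t-t_0|/R_k^2\big)^{1/2},\qquad M(t_0,R)\le2\rho_k\max(R^{-1},R_k^{-1}).
\end{equation}
Along a subsequence, $v(s_k+\rho_k^2t,\rho_kx)$ converges to some $\tilde v\in\cL$, and the angles converge as well. The limit satisfies $\tilde h(0,1)=\eps_0$ and $\tilde\rho\le2$. By Step 4 and Lemma~\ref{limits}(iv), it is a bubble. Thus $\tilde\phi=\pm2\arctan(\lambda/r)$ by \cite{Cooper}, and $\lambda\ge\eps_0/4$.

After integration by parts, $b$ is a linear functional of the bounded function $\phi$, so it passes to this limit. By \eqref{b3}, for every large fixed $a$,
\[
|b(s_k,a\rho_k)|\ge2\eps_0\rho_k\qquad\text{for large }k .
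\]
Fix $\delta\in(0,1)$. We change the arguments of $b$ in three stages:
\[
(s_k,a\rho_k)\ \longrightarrow\ (s_k,aR_k)\ \longrightarrow\ (0,aR_k)\ \longrightarrow\ (0,\delta R_k).
\]
For the first and third stages we sum \eqref{b2} over dyadic scales. For the second we use \eqref{b1}. By \eqref{pick}, the total change is at most $C\rho_k/a+C_{a,\delta}\,\rho_k^2/R_k$. Choosing $a$ large, we find
\begin{equation}\label{blow}
|b(0,\delta R_k)|\ge\eps_0\rho_k\qquad\text{for large }k .
\end{equation}
By \eqref{b1} and the monotonicity of $M$,
\[
M(0,\delta L_k)\ge M(0,\delta R_k)\ge c\,\delta^{-1}M(0,L_k),
\]
where $c>0$ is independent of $\delta$ and of the sequence.

Fix $\delta$ with $c\,\delta^{-1}\ge\delta^{-3/4}$. Since $(L_k)$ was arbitrary, $M(0,R)\le\delta^{3/4}M(0,\delta R)$ for all large $R$. Hence $M(0,R)=O(R^{-3/4})$. By \eqref{b2}, $b(0,R)$ is then bounded for $R\ge1$. Now \eqref{blow} shows that $\rho_k$ is bounded along the subsequence, and so is $L_kM(0,L_k)\le2\rho_k$. But $RM(0,R)$ increases to $\sup\rho$ as $R\to\infty$. So $\rho$ is bounded, and Step 4 finishes the proof.
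\end{proof}

\appendix

\section{Unique continuation}\label{sec:ucp}

We treat the space variable as the evolution variable. The compact support in time enters through the uncertainty principle.

\begin{Lemma}\label{ucp}
Let $\Phi$ and $y^2H$ belong to $L^2(\R\times(0,\infty))$ and be supported in $0\le s\le1$. Suppose that $i\Phi_s+\Phi_{yy}=H$ on $\R\times(0,\infty)$. Set $f(y)=\|\Phi(\cdot,y)\|_{L^2}$ and $g(y)=\|H(\cdot,y)\|_{L^2}$. If
\begin{equation}\label{hyp}
g(y)\le C_0(y^{-2}+y^{-4})\operatorname*{ess\,sup}_{y'\ge y}f(y')\qquad\text{for a.e.\ }y>0,
\end{equation}
then $\Phi=0$.
\end{Lemma}

\begin{proof}
All suprema below are essential suprema. Take the Fourier transform in $s$, with the sign chosen so that $\hat\Phi_{yy}+\omega\hat\Phi=\hat H$. Let $R>0$ be a point with $f(R)<\infty$; almost every point has this property. Note that $g\in L^1(R,\infty)$. For a.e.\ $\omega$ we have $\hat\Phi\in H^2(R,\infty)$ and $\hat H\in L^1(R,\infty)$. Hence, for $y\ge R$ and $k>0$,
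\begin{align}
\hat\Phi(y)&=\int_y^\infty\frac{\sin k(y'-y)}k\,\hat H(y')\,dy'&&\text{if }\omega=k^2,\label{volt}\\
\hat\Phi(y)&=e^{-k(y-R)}\hat\Phi(R)-\int_R^\infty G_k(y,y')\hat H(y')\,dy'&&\text{if }\omega=-k^2.\label{green}
\end{align}
Here $G_k$ is the Dirichlet Green function, which satisfies $0\le G_k\le(2k)^{-1}e^{-k|y-y'|}$.

\smallskip
\textit{Step 1: Faster than exponential decay.}
Let $\lambda\ge1$. Consider the operator on $L^2(0,1)$ which applies the unitary Fourier transform and restricts to $[-\lambda^2,\lambda^2]$. It is compact. Its norm is less than one, since a nonzero entire function cannot vanish on an interval. Hence
\[
f(y)\le C_\lambda\|\hat\Phi(\cdot,y)\|_{L^2(|\omega|>\lambda^2)}.
\]
By \eqref{volt}, \eqref{green} and Minkowski's inequality,
\[
f(y)\le C_\lambda\Big(e^{-\lambda(y-R)}f(R)+\int_R^\infty e^{-\lambda(y-y')_+}g(y')\,dy'\Big).
\]
In particular, $f$ is bounded on $[R,\infty)$. Let $R\ge1$ and $\Theta_b=\sup_{y\ge R}e^{\lambda\min(y,b)}f(y)$, which is finite. Since the weight is nondecreasing, \eqref{hyp} gives
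\[
\Theta_b\le C_\lambda\big(e^{\lambda R}f(R)+2C_0R^{-1}\Theta_b\big).
\]
We take $R$ large and let $b\to\infty$. It follows that $e^{\lambda y}f(y)$ is bounded on $[\delta,\infty)$ for all $\lambda,\delta>0$. By \eqref{hyp}, the same holds for $g$.

\smallskip
\textit{Step 2: Vanishing.}
By Step 1, formula \eqref{volt} also holds for a.e.\ $\omega=-k^2<0$, with $\sinh$ in place of $\sin$. We use this formula for $\omega>-\lambda^2$, and \eqref{green} for $\omega<-\lambda^2$. In both ranges the kernel is bounded by $\lambda^{-1}e^{\lambda(y'-y)}$. For a.e.\ $R>0$, the finite quantity $\Theta=\sup_{y\ge R}e^{\lambda y}f(y)$ thus satisfies
\[
\Theta\le e^{\lambda R}f(R)+2C_0\lambda^{-1}(R^{-1}+R^{-3})\,\Theta .
\]
For large $\lambda$ we get $f(y)\le2e^{-\lambda(y-R)}f(R)$. Letting $\lambda\to\infty$ and then $R\to0$ shows that $f=0$.
\end{proof}

\end{document}
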